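# Existential Presburger arithmetic with divisibility is NEXPTIME-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** The existential theory of the integers with addition, order and divisibility has been known to be decidable since the 1970s. We determine its complexity: it is NEXPTIME-complete, even without order, negation and disjunction. In particular, it is not in NP. By contrast, we show that deciding whether an existential linear $p$-adic sentence holds for every prime $p$ is NP-complete.

## 1. Introduction

Let EPAD be the problem of deciding existential sentences of $(\mathbb Z;0,1,+,-,<,\mid)$, with coefficients in binary. Both sides of a divisibility may contain variables.

### Previous results

- Bel'tyukov [Be] and Lipshitz [L1] proved that EPAD is decidable.
- Lipshitz [L2] proved NP-hardness, and membership in NP for each fixed number of divisibilities.
- Lechner, Ouaknine and Worrell [LOW] proved membership in NEXPTIME. The exact complexity, and even membership in NP, remained open.
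- The strongest lower bound I know of is PP-hardness, from a 2026 preprint that I recall as due to Barros, Cadilhac and Pérez [BCP]. It also gives polynomial-size formulas forcing $v=(2^{2^k}+1)u$.

I had no access to the literature, so attributions are from memory. No proof below depends on [BCP].

### New results

**Theorem A.** *EPAD is NEXPTIME-complete under polynomial-time many-one reductions. Hardness holds already for conjunctions of conditions*
$$x=1,\qquad x+y=z,\qquad x\mid y, \tag{1}$$
*whether the variables range over $\mathbb Z$ or over $\mathbb N$.*

By the nondeterministic time hierarchy theorem, it follows unconditionally that EPAD is not in NP.

**Corollary B.** *Reachability in parametric one-counter automata is NEXPTIME-complete. Satisfiability of word equations with Presburger length constraints is NEXPTIME-hard.*

A system of divisibilities asks for one tuple satisfying valuation inequalities at all primes. If the tuple may depend on the prime, one obtains an instance of the *$p$-universality problem*, defined in §6. Haase and Mansutti [HM] placed this problem in coNEXPTIME and left open whether that bound is tight.

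**Theorem C.** *The $p$-universality problem for existential linear $p$-adic arithmetic is NP-complete.*

### Method

Fehm and Touchard [FT] study linear structure one place at a time. Finitely many places are independent, by weak approximation. But all finite places together with the sign determine a rational number, and this lets multiplication back into a linear language [FT, Remark 1.3].

Divisibility is exactly the infinite conjunction of their predicates $L_p$:
$$a\mid b\iff |b|_p\le |a|_p\ \text{ for all primes }p.$$
Like them, we define multiplication in a linear language. In §2 we identify an unknown quotient place by place, and obtain short definitions of multiplication on a doubly exponential range. In §4 we use the independence of places to store a Subset Sum instance in one rational number. In §6 we eliminate vector variables in favour of their valuations, as in [FT, §3], but uniformly in $p$. Borrowed ideas are credited where they occur.

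### Results used

Besides textbook facts and the upper bound of [LOW], Theorem A uses the following.

**(F1)** For each odd $d>1$ there is a prime modulo which $2$ has order exactly $d$. This is a case of the Bang–Zsigmondy theorem.

**(F2)** Subset Sum is NP-complete under logspace reductions. Sums and products of lists of binary integers, and integer quotients, are computable in logspace [CDL, HAB].

**(F3)** Let $R(w,i)$ be a PSPACE predicate. From $w$ and $1^r$ one can construct in polynomial time a quantified Boolean formula that expresses $R(w,i)$ for $0\le i<2^r$, with the $r$ bits of $i$ as its free variables. This is the Stockmeyer–Meyer construction [SM], with those bits of the initial configuration left free.

## 2. Multiplication from divisibility

We read $a\mid b$ as $b\in a\mathbb Z$. A *system* is a finite conjunction of conditions $f=g$ and $f\mid g$, where $f,g$ are affine forms with integer coefficients. Variables range over $\mathbb Z$. In notation such as $S(u,v)$, the variables not displayed are existentially quantified, and each use of $S$ gets fresh copies of them.

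Put $M_k=2^{2^k}$, so that $M_{k+1}=M_k^2$.

The first lemma is an order-free variant of the scaling formulas of [BCP]. It is essential that the recursion calls itself only once.

**Lemma 1.** *For $k\ge1$ there is a system $S_k(u,v)$, with $O(k)$ conditions and bounded coefficients, that holds exactly when $v=M_ku$.*

*Proof.* Let $S_1(u,v)$ be $v=4u$. Let $S_{k+1}(u,v)$ be
$$u'=w-u,\quad v'=v-w,\quad S_k(u',v'),\quad 4u\mid w,\quad w\mid v,\quad (w+u)\mid(v-u).$$
Write $M=M_k$. If $v=M^2u$, then $w=Mu$ satisfies these conditions.

Conversely, suppose they hold. If $u=0$, then $w=0$ and hence $v=0$. Otherwise $a=w/u$ is an integer divisible by $4$. By induction $v-w=M(w-u)$, so
$$v=\bigl((M+1)a-M\bigr)u,\qquad v-u=(M+1)(a-1)u.$$
Since $a$ is even, $a+1$ and $a-1$ are coprime. The last two divisibilities therefore give
$$a\mid M,\qquad (a+1)\mid(M+1).$$
We now determine $a$ at every place.

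*Odd primes.* Since $a\mid M$, it is a unit at each odd prime. Thus $a=\pm2^j$ with $2\le j\le2^k$.

*The prime $2$.* The odd number $a+1$ has absolute value at least $3$, so it has an odd prime factor $q$. As $2^{2^k}\equiv-1\pmod q$, the order of $2$ modulo $q$ is $2^{k+1}$. Also $2^{2j}=a^2\equiv1\pmod q$. Hence $j=2^k$.

*The sign.* If $a=-M$, then $q$ divides both $M-1$ and $M+1$, which is impossible.

So $a=M$ and $v=M^2u$. ∎

Next we use the classical principle that a congruence with a large enough modulus is an equality. Let $P_k(x,y,z)$ be the system
$$S_k(1,m),\qquad S_k(y,v),\qquad (m+x)\mid(v+z).$$

**Lemma 2.** *If $z=xy$, then $P_k(x,y,z)$ holds. Conversely, if $P_{\ell+2}(x,y,z)$ holds and $|x|,|y|,|z|\le M_\ell$, then $z=xy$.*

*Proof.* Since $M_ky+z=(M_k+x)y+(z-xy)$, the system $P_k$ says that $M_k+x$ divides $z-xy$. This proves the first claim. For the second, put $R=M_\ell\ge2$. Then
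$$|z-xy|\le R^2+R<R^4-R\le M_{\ell+2}+x,$$
so $z-xy=0$. ∎

With order available, the bounds in Lemma 2 could be imposed directly. The next proof imposes them using divisibility alone.

**Proposition 3.** *In time polynomial in $h$, one can construct systems $\mathrm{Mul}_h(x,y,z)$ and $\mathrm{Pos}_h(t)$ such that:*

1. *$\mathrm{Mul}_h(x,y,z)$ implies $z=xy$, and it holds whenever $z=xy$ and $|x|,|y|,|z|\le M_h$.*
2. *$\mathrm{Pos}_h(t)$ implies $t\ge0$, and it holds whenever $0\le t\le M_h$.*

*Proof.* **Step 1: a number with many divisors.** Let $E$ be the product of the first $h+2$ odd primes. Its bit length $\ell$ is polynomial in $h$. Put $D=2^E-1$, so $D<M_\ell$.

Applying (F1) to the divisors $d>1$ of $E$ shows that $D$ has at least $2^{h+2}-1\ge2^h+2$ distinct prime factors. Thus $D$ has at least $4M_h$ positive divisors.

We define $D$ by a system. First define $R=M_\ell$ by $S_\ell(1,R)$. Binary exponentiation computes $2^E$ from $2$ with at most $2\ell$ multiplications, and every intermediate value divides $R$. Express each multiplication $z=xy$ by
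$$z\mid R,\qquad P_{\ell+2}(x,y,z).$$
The correct values satisfy these conditions. By Lemma 2 and induction, no others do.

**Step 2: nonvanishing.** The condition $t\ne0$ is defined by the system
$$t\mid r,\qquad s\mid(r+1),\qquad t\mid r',\qquad (s+4)\mid(r'+1).$$
(Definitions of this kind occur in Starchak's work on coprimality [St].) Indeed, by Bézout's identity, the system says that for some $s$, both $s$ and $s+4$ are coprime to $t$. For $t\ne0$, such an $s$ exists by the Chinese remainder theorem. For $t=0$, both would have to be $\pm1$, which is impossible.

**Step 3: boundedness.** Let $\mathrm{Bd}(x)$ be
$$d_1\mid D,\qquad d_2\mid D,\qquad d_1-d_2\ne0,\qquad (2x+1)\mid(d_1-d_2).$$
This implies $|2x+1|\le2D$, and hence $|x|\le D<M_\ell$.

Conversely, if $|x|\le M_h$, then $0<|2x+1|<4M_h$. By the pigeonhole principle, two distinct positive divisors of $D$ are congruent modulo $2x+1$. So $\mathrm{Bd}(x)$ holds.

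**Step 4: the two systems.** Define $\mathrm{Mul}_h(x,y,z)$ as
$$\mathrm{Bd}(x),\quad \mathrm{Bd}(y),\quad \mathrm{Bd}(z),\quad P_{\ell+2}(x,y,z).$$
Claim 1 follows from Step 3 and Lemma 2. Define $\mathrm{Pos}_h(t)$ as
$$t=z_1+z_2+z_3+z_4,\qquad \mathrm{Mul}_h(x_i,x_i,z_i)\quad(1\le i\le4).$$
Claim 2 follows from Lagrange's four-square theorem. ∎

## 3. Short definitions of long numbers

A *program* of length $s$ is a list of instructions computing natural numbers $a_0=1,a_1,\dots,a_s$. Each new term is obtained from two earlier terms $a,b$ as $a+b$, $a-b$, $ab$ or $\lfloor a/b\rfloor$. Our programs never form a negative difference or divide by zero. By induction, $a_t\le M_t$.

Programs can compute remainders. By repeated squaring, they can also compute $a^e$, for a specified exponent $e$, in $O(\log e)$ steps.

**Lemma 4.** *From a program one can construct in polynomial time a solvable system in which designated variables are forced to equal $a_0,\dots,a_s$.*

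*Proof.* Sums and differences are linear equations. For products use $\mathrm{Mul}_s$. Express $q=\lfloor a/b\rfloor$ by
$$\mathrm{Mul}_s(q,b,c),\qquad \mathrm{Pos}_s(a-c),\qquad \mathrm{Pos}_s(b-1-a+c).$$
By Proposition 3, every solution has the correct values. For the correct values, all arguments lie in $[0,M_s]$, so a solution exists. ∎

The next proposition is essentially due to Bertoni, Mauri and Sabadini [BMS]. We prove the form we need.

**Proposition 5.** *Let $F:\{0,1\}^*\to\mathbb N$ satisfy $F(w)<2^{2^{r(|w|)}}$ for a polynomial $r$. Suppose that the predicate "bit $i$ of $F(w)$ is $1$", with $i$ in binary, is in PSPACE. Then a program computing $F(w)$ can be constructed from $w$ in polynomial time.*

*Proof.* Write $r=r(|w|)$. By (F3), construct a formula $\Psi$ for the bit predicate, using only $\neg,\wedge,\exists$. Let its variables be $X_0,\dots,X_{m-1}$, where $m\geq 1$ and the first $r$ are the free ones. Put $N=2^m$.

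Identify each assignment with the integer $\sum_jX_j2^j$. Every subformula then defines a function $f:\{0,\dots,N-1\}\to\{0,1\}$. Set
$$T_f(b)=\sum_{i<N}f(i)b^i.$$
Since $F(w)=T_\Psi(2)\bmod2^{2^r}$, it suffices to compute $T_\Psi(2)$. We use the following identities, in which $b\ge4$.

*Change of base.* If $B\ge b^{N^4}$ and $2\le c\le b^{N^2}$, then
$$T_f(c)=T_f(B)\bmod(B-c). \tag{2}$$
Indeed, $T_f(B)\equiv T_f(c)\pmod{B-c}$. Moreover $0\le T_f(c)<c^N\le B-c$, because $c^N+c\le2b^{N^3}\le B$.

*Variables and negation.* With $J=(b^N-1)/(b-1)$,
$$T_{X_j}(b)=\frac{b^{2^j}J}{1+b^{2^j}},\qquad T_{\neg f}(b)=J-T_f(b). \tag{3}$$

*Conjunction.* With $c=b^N$,
$$T_{f\wedge g}(b)=\Bigl(T_f(bc)\,T_g(c^{N-1})\bmod(c^N-1)\Bigr)\bmod c. \tag{4}$$
To see this, note that modulo $c^N-1$ the product is congruent to
$$\sum_{d<N}c^d\sum_{i<N}f(i)\,g\bigl((i-d)\bmod N\bigr)\,b^i.$$
Each inner sum is at most $J<c-1$. So this expression is the least nonnegative residue, and its lowest base-$c$ digit is $T_{f\wedge g}(b)$. Both $bc$ and $c^{N-1}$ are at most $b^{N^2}$, so (2) applies to them.

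*Quantification.* Let $f^{(j)}$ be $f$ with the input $X_j$ negated. Then $\exists X_j\,f=\neg(\neg f\wedge\neg f^{(j)})$, and
$$T_{f^{(j)}}(b)=b^{2^j}\,T_{f\wedge\neg X_j}(b)+T_{f\wedge X_j}(b)/b^{2^j}. \tag{5}$$

From $\Psi$ we thus obtain a list of functions $f_1,\dots,f_n=\Psi$, with $n=O(|\Psi|)$, in which each member is a variable or arises from earlier members by an operation in (3)–(5). Put
$$b_t=4^{N^{4(n+1-t)}}\qquad(1\le t\le n).$$
These numbers take $O(mn)$ squarings to compute.

Now compute $T_{f_t}(b_t)$ for $t=1,\dots,n$ in turn. For $t'<t$ we have $b_{t'}\ge b_t^{N^4}$, so (2) supplies every value of $T_{f_{t'}}$ needed at stage $t$. Each stage takes $O(m)$ instructions. Finally, (2) with $b=4$ and $B=b_n$ yields $T_\Psi(2)$. ∎

## 4. Subset Sum in one rational number

The next lemma is a variant of the Manders–Adleman reduction to quadratic congruences [MA]. We prove it by explicit weak approximation. The $i$-th weight is approximated at the real place by a rational number that is integral at every prime except the $i$-th.

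**Lemma 6.** *From a Subset Sum instance $(w_1,\dots,w_n;t)$ of natural numbers, with $n\ge1$, one can compute in logspace natural numbers $K,A,U,V$ such that the instance is solvable if and only if*
$$\exists X\in\mathbb Z:\qquad U\le X<V,\qquad K\mid X(A-X). \tag{6}$$

*Proof.* Put $W=1+t+\sum_iw_i$, and let $e$ be the bit length of $4nW$. Let $p_i$ be the $i$-th prime, and set
$$q_i=p_i^e,\qquad \alpha_i=p_i\left\lfloor p_i^{e-1}w_i/W\right\rfloor+p_i+1.$$
Then $p_i\nmid\alpha_i$, and
$$0<\frac{\alpha_i}{q_i}-\frac{w_i}{W}\le\frac{p_i+1}{p_i^e}\le2^{2-e}<\frac1{nW}.$$
For $I\subseteq\{1,\dots,n\}$ write $w(I)=\sum_{i\in I}w_i$, and put
$$K=\prod_iq_i,\qquad A_I=\sum_{i\in I}\alpha_i\frac K{q_i},\qquad A=A_{\{1,\dots,n\}}.$$
Summing the approximations gives
$$\frac{w(I)}W\le\frac{A_I}K<\frac{w(I)+1}W\le1. \tag{7}$$

We claim that the solutions of $K\mid X(A-X)$ in $[0,K)$ are exactly the numbers $A_I$. Modulo $q_i$, we have $A_I\equiv A$ if $i\in I$, and $A_I\equiv0$ otherwise. So every $A_I$ is a solution.

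Conversely, let $X\in[0,K)$ be a solution. Since $p_i\nmid A$, the prime $p_i$ cannot divide both $X$ and $A-X$. Hence $X\equiv0$ or $X\equiv A$ modulo $q_i$. Let $I$ be the set of indices where the second case occurs. Then $X\equiv A_I\pmod K$, so $X=A_I$. This proves the claim.

Set $U=\lceil tK/W\rceil$ and $V=\lceil(t+1)K/W\rceil$. Then $0\le U\le V\le K$. By (7), $U\le A_I<V$ holds exactly when $w(I)=t$. This proves the equivalence.

The primes $p_i$ have $O(\log n)$ bits and can be found by trial division. The rest of the computation consists of a constant number of rounds of the arithmetic operations in (F2), applied to lists of polynomial size. It therefore runs in logspace. ∎

## 5. Proofs of Theorem A and Corollary B

### Proof of Theorem A

The upper bound is [LOW]. For hardness, let $L\in\mathrm{NTIME}(2^{n^c})$. The padded language
$$\{w\#0^{2^{|w|^c}}:w\in L\}$$
is in NP. By (F2) and Lemma 6, a logspace transducer maps the padded form of any word $w$ to numbers $K,A,U,V$ such that $w\in L$ if and only if (6) holds.

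These numbers have $2^{\mathrm{poly}(|w|)}$ bits. Any specified bit can be computed in space polynomial in $|w|$: simulate the transducer, keeping its input and output positions in binary counters, without storing the padding or the output.

By Proposition 5, we can construct from $w$ in polynomial time a program, of length $s$ say, that computes all four numbers. Take its system from Lemma 4, and add
$$\mathrm{Pos}_s(X-U),\qquad \mathrm{Pos}_s(V-1-X),\qquad \mathrm{Mul}_{s+1}(X,A-X,Z),\qquad K\mid Z.$$

By Proposition 3, every solution gives a witness for (6). Conversely, let $X$ satisfy (6). Then $X-U$ and $V-1-X$ lie in $[0,M_s]$. Also $|X|,|A-X|\le M_s$, so $|X(A-X)|\le M_{s+1}$. Proposition 3 shows that $X$ extends to a solution.

Thus the system is solvable exactly when $w\in L$. Introducing variables for partial sums puts it in the form (1) over $\mathbb Z$.

To pass to $\mathbb N$, replace each variable $x$ by $x'-x''$ with $x',x''\in\mathbb N$, and add
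$$(x'+x'')\mid2x',\qquad (x'+2x'')\mid2x'.$$
These conditions hold if $x'x''=0$. If $x',x''>0$, they would force both $x'+x''$ and $x'+2x''$ to equal $2x'$, which is impossible. So they say precisely that $|x|=x'+x''$.

Now replace each original condition $x\mid y$ by $(x'+x'')\mid(y'+y'')$. Rearrange the equations to have nonnegative coefficients, and again introduce partial sums. This gives the form (1) over $\mathbb N$. ∎

### Proof of Corollary B

A parametric one-counter automaton has a counter ranging over $\mathbb N$. Its transitions add or subtract constants or parameters, or test for zero. Reachability asks whether some parameter values in $\mathbb N$ permit a run between two given configurations. Haase, Kreutzer, Ouaknine and Worrell [HKOW] reduce this problem to EPAD in nondeterministic polynomial time, so it is in NEXPTIME.

For hardness we use their converse encoding. Given a conjunction (1) over $\mathbb N$, make its variables parameters. Start with counter zero and concatenate one block for each condition:

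- For $x=1$: add $x$, subtract $1$, test for zero.
- For $x+y=z$: add $x$, add $y$, subtract $z$, test for zero.
- For $x\mid y$: add $y$, subtract $x$ any number of times, test for zero.

The end is reachable exactly when the parameters satisfy the conjunction.

For word equations, represent each numerical variable by the length of a word variable. Linear equations become length constraints. For each condition $x\mid y$, take fresh word variables $Y,Z$ over $\{\mathtt a,\mathtt b\}$ and impose
$$\mathtt aZ=Z\mathtt a,\qquad Z\mathtt bY=YZ\mathtt b,\qquad (x=y=0)\ \vee\ (x=|Z|+1\wedge y=|Y|).$$
The first equation says $Z\in\mathtt a^*$. The word $Z\mathtt b$ is then primitive, so the second says $Y\in(Z\mathtt b)^*$. Hence these constraints express $x\mid y$. ∎

## 6. When the witness may depend on the prime

An *existential linear $p$-adic sentence* $\Phi$ has field variables $\mathbf x$ over $\mathbb Q_p$ and value variables over $\mathbb Z\cup\{\infty\}$. Its matrix is a Boolean combination of:

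- equations $f(\mathbf x)=0$;
- conditions $v_p(f(\mathbf x))=\delta$, with $\delta$ a value variable;
- linear inequalities in the value variables.

Here $f$ is affine, and all coefficients are binary integers independent of $p$. Variables over $\mathbb Z_p$ are obtained by requiring nonnegative valuation. The *$p$-universality problem* asks whether $\Phi$ holds for every prime $p$. For one fixed prime, membership in NP is due to Guépin, Haase and Worrell [GHW].

The following lemma is a form of the basis description of tropical linear spaces, familiar from Dress and Wenzel's valuated matroids. Let $0\ne H\subseteq\mathbb Q^m$ be a subspace. Call $B\subseteq\{1,\dots,m\}$ a *basis* if the projection $H\to\mathbb Q^B$ is bijective. On $H$ we then have
$$y_j=\sum_{i\in B}c_{ji}y_i\qquad(1\le j\le m)$$
with rational $c_{ji}$. For $c_{ji}\ne0$, put $e_{ji}=v_p(c_{ji})$.

**Lemma 7.** *A vector $\gamma\in\mathbb Z^m$ is the vector of valuations of a point of $H\otimes\mathbb Q_p$ if and only if there are a basis $B$ and integers $r_i$ $(i\in B)$ such that, for every $j$:*

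*(a) $e_{ji}+\gamma_i\ge\gamma_j$ whenever $c_{ji}\ne0$;*

*(b) the sum $\sigma_j=\sum_i p^{-e_{ji}}c_{ji}r_i$, taken over those $i$ that give equality in (a), is a $p$-adic unit.*

*When such $r_i$ exist, they can be chosen in $[0,p)$.*

*Proof.* Given (a) and (b), set $y_i=p^{\gamma_i}r_i$ for $i\in B$. Then $p^{-\gamma_j}y_j\equiv\sigma_j\pmod p$, so $v_p(y_j)=\gamma_j$ for all $j$.

Conversely, let $y$ have valuation vector $\gamma$. Take a matrix whose columns form a vector space basis of $H$, and let $\Delta_B$ be its maximal minor with row set $B$. Choose a basis $B$ minimizing $v_p(\Delta_B)-\sum_{i\in B}\gamma_i$. For $j\notin B$, Cramer's rule gives
$$c_{ji}=\pm\Delta_{(B\setminus\{i\})\cup\{j\}}/\Delta_B,$$
so minimality gives (a). For $j\in B$, (a) is trivial. Choose $r_i\in[0,p)$ congruent to $p^{-\gamma_i}y_i$ modulo $p$. Then $\sigma_j\equiv p^{-\gamma_j}y_j\pmod p$, which gives (b). ∎

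### Proof of Theorem C

The problem contains integer programming, so it is NP-hard. We show that it is in NP.

**Branches.** Choose which value variables are infinite and which of the forms $f$ vanish. Choose compatible truth values for the atoms that make the matrix true, and a direction for each failed equality between finite values. Call these choices a *branch*. Branches have polynomial size and do not depend on $p$. The sentence holds at $p$ exactly when some branch is realizable at $p$.

Let $f_1=1,f_2,\dots,f_m$ be the nonvanishing forms of a branch, with the constant form included. Homogenize all forms. Let $H$ be the image under $(f_1,\dots,f_m)$ of the common rational kernel of the vanishing forms, and discard the branch if $H=0$.

The branch is realizable at $p$ exactly when some point of $H\otimes\mathbb Q_p$ has a valuation vector $\gamma\in\mathbb Z^m$ satisfying a system $\Theta$ of linear inequalities with auxiliary integer variables. Here $\Theta$ is obtained by substituting $\gamma_j-\gamma_1$ for $v_p(f_j)$. Both $H$ and $\Theta$ are computable in polynomial time.

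**One prime.** A *certificate at $p$* consists of a branch, a basis $B$, integers $r_i$, and a solution of $\Theta$ satisfying (a) and (b). It can be checked in polynomial time. By Lemma 7, one exists exactly when $\Phi$ holds at $p$.

It can be chosen of size polynomial in $|\Phi|+\log p$. Indeed, take $r_i\in[0,p)$ and fix which inequalities in (a) are equalities and which are strict. This fixes the $\sigma_j$. What remains is a solvable system of integer linear inequalities, and such a system has a solution of polynomial bit length [GS].

**All primes.** Suppose $\Phi$ holds at every prime. Over all branches and bases, the numerators and denominators of the $c_{ji}$ are bounded in absolute value by $2^{\mathrm{poly}(|\Phi|)}$. By Bertrand's postulate, there is a prime $p_0$ above this bound with polynomial bit length. Take a polynomial-size certificate at $p_0$. In it, every $e_{ji}$ is zero.

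Let $\Delta\ne0$ be the product of the numerators and denominators of its nonzero $c_{ji}$ and of its $\sigma_j$. Then $\Delta$ has polynomial bit length. At each prime $p\nmid\Delta$, the $e_{ji}$ are still zero, and the $\sigma_j$ are the same rational numbers and are $p$-adic units. So the same certificate is valid at every such prime.

Universality is therefore witnessed by:

1. the prime $p_0$ and a certificate at $p_0$ with all $e_{ji}=0$;
2. the prime factorization of the resulting $|\Delta|$;
3. a certificate at each prime factor of $\Delta$.

These data have polynomial size and can be checked in polynomial time, since primality is in P. Conversely, any such data prove that $\Phi$ holds at every prime. ∎
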